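\documentclass[12pt]{llncs}
\usepackage{amsmath,amssymb,fullpage,mathptmx}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\ins}[1]{\textsc{#1}}

\begin{document}
\title{Effectively closed subshifts on groups can be\\ implemented with one extra dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\maketitle

\thispagestyle{plain}

\begin{abstract}
We show that every effectively closed subshift on a finitely generated group $G$ can be implemented by a local rule on $G\times\Z$, and on $G\times H$ for any infinite finitely generated $H$. Earlier general results needed a non-amenable factor or a third factor. The proof also covers many other extensions of $G$, split or not, including all those with an infinite polycyclic kernel. As a consequence, a product of two infinite finitely generated groups with decidable word problem has a strongly aperiodic subshift of finite type.
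\end{abstract}

\section{Introduction}

Let $G$ be a finitely generated group and $A$ a finite alphabet. A \emph{configuration} is a map $x\colon G\to A$; the group acts on configurations by left shifts. A \emph{pattern} is a nonempty finite list $(w_1,a_1),\ldots,(w_m,a_m)$, where the $w_i$ are words in the generators and their inverses and the $a_i$ are letters. It \emph{appears} in $x$ at $g$ if $x(gw_i)=a_i$ for all $i$.

The configurations that avoid a computably enumerable family of patterns form an \emph{effectively closed subshift}. (This is also called ``effectively closed by patterns''; nothing is assumed about the word problem of $G$.) A finite family of forbidden patterns is a \emph{local rule}, and it defines a \emph{subshift of finite type} (SFT). The image of an SFT under a letter-to-letter map is called \emph{sofic}.

Let $\rho\colon\Gamma\to G$ be an epimorphism. The \emph{pullback} of a subshift $X$ on $G$ is the subshift $\{x\circ\rho : x\in X\}$ on $\Gamma$. Durand, Romashchenko and Shen~\cite{drs}, and independently Aubrun and Sablik~\cite{as}, proved that the pullback of an effectively closed subshift on $\Z$ to $\Z\times\Z$ is sofic. We show that both copies of $\Z$ can be replaced by arbitrary groups.

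\begin{theorem}\label{product}
Let $G$ and $H$ be finitely generated groups, with $H$ infinite. The pullback to $G\times H$ of every effectively closed subshift on $G$ is sofic.
\end{theorem}

The product structure is not essential. Call two elements $z,z'$ of a group $N$ \emph{linked} if there is a chain $z=z_0,z_1,\ldots,z_m=z'$ in $N$, with $m\ge1$, in which any two consecutive elements generate a copy of $\Z^2$.

\begin{theorem}\label{main}
Let $\rho\colon\Gamma\to G$ be an epimorphism of infinite finitely generated groups with finitely generated kernel $N$. Assume that $\Gamma$ has a subgroup $C$ such that $\rho(C)$ has finite index in $G$ and one of the following holds:
\begin{itemize}
\item[\textup{(a)}] $C$ centralizes an infinite finitely generated subgroup $H$ of $N$;
\item[\textup{(b)}] some $z\in N$ is linked in $N$ to $czc^{-1}$ for every $c\in C$.
\end{itemize}
Then the pullback to $\Gamma$ of every effectively closed subshift on $G$ is sofic.
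\end{theorem}

Theorem~\ref{product} is case (a) with $C=G\times\{1\}$. (For finite $G$ it is trivial, since the pullback is then an SFT.) If $\Gamma$ is recursively presented, the converse holds as well. Indeed, sofic subshifts on such a group are effectively closed~\cite{abs}, and the patterns that define the pullback also define $X$. So in this case theorem~\ref{main} describes exactly the subshifts on $G$ that can be implemented on $\Gamma$.

For many kernels no assumption on the extension is needed.

\begin{corollary}\label{kernels}
Let $\rho\colon\Gamma\to G$ be an epimorphism of infinite finitely generated groups whose kernel $N$ is infinite and finitely generated. The conclusion of theorem~\ref{main} holds if $\Gamma$ has finite image in $\mathrm{Out}(N)$, for example if $N$ is central. It also holds if $N$ has a torsion-free solvable subgroup of finite index, for example if $N$ is polycyclic.
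\end{corollary}

A subshift is \emph{strongly aperiodic} if it is nonempty and the group acts freely on it.

\begin{corollary}\label{aperiodic}
The following groups have a strongly aperiodic SFT:
\begin{itemize}
\item[\textup{(i)}] the direct product of two infinite finitely generated groups with decidable word problem;
\item[\textup{(ii)}] any finitely generated group with a normal subgroup isomorphic to $\Z^d$, $d\ge1$, such that the quotient is infinite and has decidable word problem.
\end{itemize}
\end{corollary}

For recursively presented groups the assumption on the word problem in (i) is necessary, by a theorem of Jeandel~\cite{jeandel-ap}.

Theorem~\ref{main} is proved in sections~\ref{sec:idea}--\ref{sec:linked}, and the corollaries in section~\ref{sec:adjust}. Before that, let us recall what was known.

Hochman~\cite{hochman} implemented effective $\Z^d$-systems with two extra dimensions, and for subshifts one of them was removed in~\cite{drs,as}. Barbieri and Sablik~\cite{bs} extended Hochman's theorem to semidirect products $\Z^d\rtimes G$ with $d\ge2$, and Barbieri~\cite{barbieri} to products $G\times H_1\times H_2$ with both $H_i$ infinite. The closest result to theorem~\ref{product} is due to Barbieri, Sablik and Salo~\cite{bss}. They obtain its conclusion, and corollary~\ref{aperiodic}(i), when one of the two infinite factors is non-amenable and the other has decidable word problem. The recent account in~\cite[Theorem~2.38]{bb} lists these two results on products. As far as we know, the case of two amenable factors was open, even for $G\times\Z$.

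For subshifts, the pullback theorems just mentioned are special cases of theorems~\ref{product} and~\ref{main}. Several of them also apply to non-expansive actions on a Cantor set, where the analogue of theorem~\ref{product} is false (see section~\ref{sec:remarks}). There are also results with a trivial kernel~\cite{selfsim,blot} or an infinitely generated one~\cite{lamp}, which our theorems do not cover.

We use the theorem of~\cite{drs,as} as a black box, together with theorems of Seward~\cite{seward} and Mozes~\cite{mozes} that are stated below. Several ideas are borrowed. Drawing planes in a group by means of Seward's theorem is due to Jeandel~\cite{jeandel-tl} and is the basis of~\cite{barbieri}. Controlling a substitution tiling by an effectively closed sequence comes from~\cite{sadic}. Toeplitz sequences keep infinitely many bits apart in~\cite{hochman,bs}, and data are passed along chains of commuting directions in~\cite{blot}. What we add is a way for unsynchronized planes to cooperate while each keeps only a bounded number of bits per column.

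\section{The idea of the construction}
\label{sec:idea}

Think of the case $\Gamma=G\times\Z$, and call the second coordinate \emph{height}. Cut $G$ into bi-infinite paths. Then $\Gamma$ is cut into planes, and each column of a plane carries one letter of the configuration to be checked. A plane can check its own sequence of letters. But a forbidden pattern is usually spread over many planes, and no single plane sees it.

We therefore trace each forbidden pattern by a walk in $G$ and send one bit along this walk. The bit means ``all the letters met so far agree with the pattern'', and a rule is violated if it survives to the end. Four problems have to be solved.

\begin{itemize}
\item Infinitely many checks are in progress at once, and the alphabet is finite. So each step of each check can own only a sparse set of rows and columns.

\item Nevertheless, each step must be able to serve every column, since the pattern may appear anywhere.

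\item In a non-split extension, a loop in $G$ may change the height, so the planes cannot share a clock. A plane that receives a bit must find out to which step of which check it belongs.

\item The bit must be sent at exactly the height where the next plane listens, and this must happen at all steps of the walk, whatever the offsets between the planes.
\end{itemize}

After some preparation (sections~\ref{sec:walks} and~\ref{sec:planes}), we solve the first two problems in section~\ref{sec:board}, the third in section~\ref{sec:sender}, and the last in sections~\ref{sec:program} and~\ref{sec:check}. This proves case (a). Case (b) uses the same tools and is treated in section~\ref{sec:linked}.

\section{Forbidden walks}
\label{sec:walks}

Fix an effectively closed subshift $X$ on $G$. Since $\rho(C)$ is finitely generated, we may shrink $C$ and assume that it has a finite symmetric generating set $S$ with $1\in S$. Elements of $\Gamma$ will be called \emph{cells}.

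As $N$ is finitely generated, a local rule can force a configuration on $\Gamma$ to be constant on the cosets of $N$, that is, to have the form $x\circ\rho$. We impose this rule. It remains to add layers that can be filled correctly if and only if $x\in X$.

Choose a finite set $D\subset\Gamma$ with $1\in D$ and $G=\rho(C)\rho(D)$, and put
\[
y(p)=\bigl(x(\rho(pd))\bigr)_{d\in D}.
\]
The letter $y(p)$ is visible to local rules, and $y$ is constant on the cosets of $N$. For each $d\in D$ and each generator (or inverse generator) $g$ of $G$, fix an equality $\rho(d)g=\rho(c)\rho(d')$, where $c$ is a word over $S$ and $d'\in D$. With this finite table, every word in the generators of $G$ can be computably rewritten as $\rho(c)\rho(d)$. Hence the appearance of a pattern at $\rho(p)$ is a condition on the letters $y(pc_1),\ldots,y(pc_m)$, for some computable words $c_i$ over $S$.

Now follow the word $c_1c_1^{-1}\cdots c_mc_m^{-1}$ and write a letter of $A^D$ at each of its positions, in all the ways that satisfy this condition. We get finitely many \emph{forbidden walks}, and the pattern appears at $\rho(p)$ exactly when one of them can be read in $y$ starting from $p$. If there are no forbidden walks, we are done. Otherwise, list them in a computable infinite sequence, with repetitions if needed.

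Number the positions of all the walks by $1,2,3,\ldots$, taking the walks one after another and going through each from its end to its start. These numbers are called \emph{levels}. The lowest level of a walk is \emph{initial} and the highest is \emph{final}. Each level $k$ has a letter $a_k\in A^D$. A non-initial level also has a move $s_k\in S$, which leads to position $k-1$. Define statements $T_k(p)$ by
\[
T_k(p)\iff
\begin{cases}
y(p)=a_k & \text{if $k$ is initial,}\\
y(p)=a_k\ \text{ and }\ T_{k-1}(ps_k) & \text{otherwise.}
\end{cases}
\]
Since $N$ is normal, $T_k(p)$ depends only on the coset $pN$. By construction,
\begin{equation}\label{goal}
x\in X\iff T_k(p)\text{ is false for all final $k$ and all $p\in\Gamma$.}
\end{equation}
Note that we never had to decide whether two words represent the same element.

\section{Planes inside the group}
\label{sec:planes}

In this section we assume (a). Seward's theorem~\cite[Theorem~1.4]{seward} says that every infinite finitely generated group $F$ has a bijection $f\colon F\to F$ without finite orbits such that $g^{-1}f(g)$ takes only finitely many values.

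\begin{lemma}\label{planes}
There are finite sets $U\subset H$, $V\subset C$ and labelings $\alpha\colon\Gamma\to U$, $\beta\colon\Gamma\to V$ such that:
\begin{itemize}
\item[\textup{(1)}] the maps $v(p)=p\alpha(p)$ and $h(p)=p\beta(p)$ are bijections of $\Gamma$;
\item[\textup{(2)}] $\alpha$ is constant on the cosets $pC$, and $\beta$ is constant on the cosets $pH$;
\item[\textup{(3)}] $h^iv^t(p)\ne p$ whenever $(i,t)\ne(0,0)$.
\end{itemize}
\end{lemma}

\begin{proof}
It is enough to label the subgroup $\Lambda=HC$ and copy the labels to its left cosets.

The subgroup $C$ is normal in $\Lambda$, and $\Lambda/C\cong H/(H\cap C)$. If this quotient is infinite, take Seward's bijection $f$ for it, and let $\alpha(p)$ be a fixed lift to $H$ of $(pC)^{-1}f(pC)$. Then $v$ maps each coset $pC$ bijectively onto $f(pC)$. If the quotient is finite, then $H\cap C$ is an infinite finitely generated abelian group. It contains an element of infinite order, and we let $\alpha$ be constantly equal to this element. In both cases $v$ is a bijection without finite orbits.

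Next take Seward's bijection $f'$ for $\rho(\Lambda)=\rho(C)$, and let $\beta(p)$ be a fixed lift to $C$ of $\rho(p)^{-1}f'(\rho(p))$. Then $h$ maps the fiber of $\rho|_\Lambda$ over $g$ bijectively onto the fiber over $f'(g)$. This gives (1) and (2). If $h^iv^t(p)=p$, then applying $\rho$ gives $i=0$, and hence $t=0$.\qed
\end{proof}

Conditions (1) and (2) are local rules. We add the labels $\alpha$, $\beta$ as a layer and impose these two rules. Since $C$ centralizes $H$, they imply
\begin{equation}\label{commute}
hv=vh,\qquad v(p)\in pN,\qquad v(ps)=v(p)s\quad\text{for } s\in S.
\end{equation}
The map $(i,t)\mapsto h^iv^t(p)$ is the \emph{plane} with origin $p$; here $i$ numbers the columns and $t$ the rows. By~\eqref{commute}, $y$ and all the $T_k$ are constant along columns, and a move $s$ takes a column to a column without distortion.

Every sofic subshift on $\Z^2$ is a letter-to-letter image of the tilings by some Wang tile set. We may put one tile in each cell $p$ and require it to match the tiles at $h(p)$ and $v(p)$. Then every plane shows a configuration of the subshift, even if its parametrization is not injective. Conversely, if (3) holds, any such configuration can be drawn on each orbit of $h$ and $v$.

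\section{Levels, registers and pointers}
\label{sec:board}

We now design the sofic subshift to be drawn on the planes. Its configurations will be called \emph{boards}.

A \emph{phase} is a profinite integer $\theta\in\Zh$, that is, a compatible choice of a residue modulo every positive integer. Phases form a compact group in which $\Z$ is dense. A phase has digits in every base; their positions are numbered from $0$.

For $b\in\{3,5\}$, scan the base-$b$ digits of $\theta$ upward and stop at the first one that is neither $0$ nor $1$. Its position $k$ is the \emph{$b$-level} of $\theta$, and its value is the \emph{stop digit}. The $k$ lower digits, read in binary, give the \emph{address} $j\in[0,2^k)$. These data depend only on $\theta\bmod b^{k+1}$. In base $2$ we stop at the first digit $1$; if its position is $k-1$, the \emph{$2$-level} is $k$. So the phases of $2$-level $k$ form one residue class modulo $2^k$. A scan that never stops gives an infinite level and no stop digit.

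A board has two phases $(\xi,\theta)$. The \emph{level of column} $i$ is the $2$-level of $\xi+i$. Row $t$ takes its $3$-level, its $5$-level, and the corresponding stop digits and addresses from $\theta+t$. For $b=3,5$ we want the following marks in cell $(i,t)$:
\begin{itemize}
\item a \emph{register mark} $R_b$, if the level of the column equals the $b$-level of the row;
\item a \emph{pointer} $P_b$, if the row has $b$-level $k\ge1$ and its address is $(\xi+i)\bmod 2^k$.
\end{itemize}
Thus the marks $R_b$ cut a row of $b$-level $k\ge 1$ into \emph{segments} of length $2^k$. Each segment starts at a column of level $k$ and contains exactly one pointer. Columns of level $k$ will store bits, and the pointers will connect them to all the other columns in turn. (This resembles the delegation of bits in~\cite{drs}.)

Each cell also shows the base-$5$ stop digit of its row and the parities of its three levels. Finally, each row carries two \emph{instructions} from a finite set. The \emph{input} instruction of a row of $3$-level $k$ will be a periodic function of $\theta+t$, with the period and the values computable from $k$. The same holds for the \emph{output} instruction and the $5$-level. They are specified in section~\ref{sec:program}.

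Three lemmas show that all this can be enforced. The first relies on Mozes' theorem~\cite{mozes} (see also~\cite{sadic}): if $\sigma$ replaces each letter by an $m\times n$ block, where $m,n\ge2$, then the configurations all of whose finite parts occur in blocks $\sigma^\ell(a)$ form a sofic subshift.

\begin{lemma}\label{automaton}
Let a finite deterministic automaton with state set $Q$ read pairs of digits in bases $m,n\ge2$, lowest digits first. Say that $w\in Q^{\Z^2}$ has phases $(\xi,\theta)$ if, for all $i,t,\ell$, the state $w(i,t)$ is reachable from the state entered after the $\ell$ lowest digit pairs of $(\xi+i,\theta+t)$. There is a sofic subshift in which every configuration has phases and every pair of phases occurs.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the finite monoid generated by the transition maps $\delta_{c,c'}\colon Q\to Q$. Let $\sigma$ replace $f\in\Sigma$ by the $m\times n$ block with $f\circ\delta_{c,c'}$ at position $(c,c')$. The entry of $\sigma^\ell(f)$ at $(i,t)$ is then
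\[
f\circ\delta_{i_{\ell-1},t_{\ell-1}}\circ\cdots\circ\delta_{i_0,t_0},
\]
where $i_0,i_1,\ldots$ and $t_0,t_1,\ldots$ are the digits of $i$ and $t$. Take the subshift from Mozes' theorem and evaluate each letter at the initial state. The result is a nonempty sofic subshift.

By compactness, a configuration of Mozes' subshift can be cut into $\sigma^\ell$-blocks for every $\ell$. Consider the pairs $(\xi,\theta)$ for which this can be done with lower left corners at the points where $m^\ell\mid\xi+i$ and $n^\ell\mid\theta+t$. These sets of pairs are nonempty, closed and decreasing in $\ell$, and a point of their intersection gives the required phases. Finally, the pairs of phases that occur form a nonempty closed $\Z^2$-invariant subset of $\Zh^2$, which must be all of $\Zh^2$.\qed
\end{proof}

So a label is displayed correctly in every cell where an automaton decides it irrevocably after finitely many digits. Apply the lemma with bases $(2,3)$ and with bases $(2,5)$. All the marks and labels related to base $b$ are then correct in the rows of finite $b$-level. In the columns of finite level, the marks $R_b$ and the parity of the column level are correct in \emph{all} rows.

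\begin{lemma}\label{clock}
Let $B$ be a finite alphabet. Consider a computable sequence of requirements of the form ``if $\theta+t\equiv c\pmod m$, then the letter at $t$ belongs to a given subset of $B$''. The sequences in $B^\Z$ that satisfy all of them for some $\theta\in\Zh$ form an effectively closed subshift.
\end{lemma}

\begin{proof}
Forbid a word of length $n$ if no $\theta$ makes it satisfy the first $n$ requirements; this is decidable. Suppose a sequence has no forbidden factor. The phases that fit the first $n$ requirements on $[-n,n]$ form a nonempty closed set, these sets decrease, and so they have a common point.\qed
\end{proof}

Apply this lemma to the sequence of instructions together with the parities of the $3$-levels and $5$-levels. By the theorem of~\cite{drs,as}, a sofic layer can write such a sequence on the rows, one letter per row. We now have three layers, each with its own phases. We require the parity labels to agree whenever two layers display the same one.

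\begin{lemma}\label{sync}
Let $b\in\{2,3,5\}$. If $\theta$ and $\theta'$ have different base-$b$ expansions, then for some integer $t$ the $b$-levels of $\theta+t$ and $\theta'+t$ are finite and have different parities.
\end{lemma}

\begin{proof}
Let $c'$ be the lowest nonzero digit of $\theta'-\theta$, at position $m$. Since $b$ is prime, there is a digit $c$ that does not stop the scan while $(c+c')\bmod b$ does. Choose $t$ so that the digits of $\theta+t$ at positions $0,\ldots,m+1$ are $0,\ldots,0,c,b-1$. The scan stops at position $m+1$ for $\theta+t$, and at position $m$ for $\theta'+t$.\qed
\end{proof}

Hence one pair $(\xi,\theta)$ serves for all three layers. Conversely, there is a board for every pair of phases such that all rows and columns have finite levels. Such pairs exist, because the other pairs form a countable union of sets of Haar measure zero.

\section{Recognizing the sender}
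\label{sec:sender}

Level $k$ will send its bits only in rows of $5$-level $k$ with stop digit $4$. The receiver looks at a column of another plane, whose phase it does not know. It can still identify the level of a row by looking at two cells of that column.

For $k\ge1$ define $d_k$ by
\[
0<d_k<3^{k+1}5^k,\qquad d_k\equiv0\pmod{3^{k+1}},\qquad d_k\equiv2\cdot5^{k-1}\pmod{5^k}.
\]
The first congruence guarantees that if $\theta$ has $3$-level $k$, then $\theta-d_k$ has the same $3$-level and address. The second gives the following test.

\begin{lemma}\label{signature}
Let $\theta$ have base-$5$ stop digit $4$. Then $\theta-d_k$ has base-$5$ stop digit $2$ if and only if the $5$-level of $\theta$ is $k-1$.
\end{lemma}

\begin{proof}
The two phases have the same digits below position $k-1$, and at that position the digit of $\theta-d_k$ is smaller by $2$ modulo $5$. If the level of $\theta$ is less than $k-1$, both stop digits are $4$. If it is $k-1$, the stop digit of $\theta-d_k$ is $2$. If it is greater, the digit of $\theta$ at position $k-1$ is $0$ or $1$, so the stop digit of $\theta-d_k$ is $3$ or $4$.\qed
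\end{proof}

\section{The program}
\label{sec:program}

Besides the empty instruction, the input instructions are $\ins{start}(a)$, $\ins{load}(a,s)$ and $\ins{read}(s)$, where $a\in A^D$ and $s\in S$. The output instructions are \ins{send} and \ins{fail}.

Each cell $p$ gets four more bits: a \emph{signal} $e(p)$, a \emph{register} $r(p)$, and two \emph{wires} $w_3(p)$, $w_5(p)$. They obey the following local rules, where $[\,\cdot\,]$ denotes a truth value.

\begin{enumerate}
\item For $b=3,5$, we have $w_b(h(p))=w_b(p)$ unless $h(p)$ has the mark $R_b$.

\item If $p$ has the pointer $P_3$, then $w_3(p)$ equals
\[
\begin{array}{ll}
[\,y(p)=a\,] & \text{under }\ins{start}(a),\\[2pt]
[\,y(p)=a\text{ and the cell }ps\text{ shows stop digit }2\,]\quad & \text{under }\ins{load}(a,s),\\[2pt]
e(ps) & \text{under }\ins{read}(s).
\end{array}
\]

\item If $p$ has the mark $R_3$, then $r(v(p))=w_3(p)$ under \ins{start} or \ins{load}, and $r(v(p))=r(p)\wedge w_3(p)$ under \ins{read}. In all other cases $r(v(p))=r(p)$.

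\item If $p$ has the mark $R_5$, then $w_5(p)=r(p)$.

\item If $p$ has the pointer $P_5$ and $w_5(p)=1$, then the output instruction is not \ins{fail}, and if it is \ins{send}, then $e(p)=1$.
\end{enumerate}

It remains to say which rows carry which instructions. We do not know where the neighbors will send and listen, so each level tries all the possibilities in turn.

Fix a level $k\ge 1$. Let $K$ be the final level of its walk and put $M=15^{K+1}$. Note that $M$ is the same for all levels of this walk, and that $d_k<M$. A \emph{job} of level $k$ is a pair $(u,u')$ of integers in $[0,M)$ such that
\begin{itemize}
\item $u$ has $3$-level $k$;
\item $u'$ has $5$-level $k$ and stop digit $4$;
\item the base-$3$ address of $u$ equals the base-$5$ address of $u'$.
\end{itemize}
The common address is the address of the job. Number the jobs $0,\ldots,J_k-1$; there is at least one. Let $q_k$ be the least prime greater than $3J_k$ and than all earlier $q$'s.

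Job number $m$ has one \emph{run} for each $n\equiv3m\pmod{q_k}$. The run occupies the three rows where $\theta+t$ equals
\begin{equation}\label{rows}
Mn+u-d_k,\qquad Mn+u,\qquad Mn+M+u'.
\end{equation}
(The schedule has period $Mq_k$, so here $\theta$ can be replaced by any integer congruent to it modulo $Mq_k$.) If $k$ is not initial, the first two rows get $\ins{load}(a_k,s_k)$ and $\ins{read}(s_k)$. If $k$ is initial, the first is left empty and the second gets $\ins{start}(a_k)$. The third row gets \ins{fail} if $k$ is final, and \ins{send} otherwise. All remaining instructions, including those of level $0$, are empty.

The first two rows of a run have $3$-level $k$ and the third has $5$-level $k$, so different levels never compete for an instruction. The numbers~\eqref{rows} increase and lie in $[M(n-1),M(n+2))$, so different runs of one level occupy disjoint intervals. The schedule is computable, as section~\ref{sec:board} requires. This completes the local rule for case (a).

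The three rows of a run have their pointers in the same columns. Take one such column, and let $p_1,p_2,p_3$ be its cells in these rows. We say that the run \emph{succeeds} in this column if $y(p_2)=a_k$ and, when $k$ is not initial,
\[
\text{the cell }p_1s_k\text{ shows stop digit }2\quad\text{and}\quad e(p_2s_k)=1 .
\]

\begin{lemma}\label{run}
Under rules 1--4, we have $w_5(p_3)=1$ if and only if the run succeeds in this column.
\end{lemma}

\begin{proof}
The three segments that contain $p_1,p_2,p_3$ start at the same column of level $k$. By rules 1--3, just above the second row the register of that column says whether the run succeeds. This register changes only in rows of $3$-level $k$ with a nonempty input instruction, and the next such row comes after the third row of the run. Rules 4 and 1 then copy its value to $w_5(p_3)$.\qed
\end{proof}

So rule 5 says that a successful run has a non-final level and produces the signal $e(p_3)=1$.

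\section{Checking the construction}
\label{sec:check}

\paragraph{There are no false alarms.}
Let $x\in X$. Take the labels from lemma~\ref{planes}, and draw on each orbit of $h$ and $v$ a board in which all levels are finite. Put $e(p)=1$ exactly when the row of $p$ has some $5$-level $k\ge1$ and stop digit $4$, and $T_k(p)$ is true.

Rules 1--4 can now be satisfied in order. On a segment of a row with a nonempty input instruction, $w_3$ is determined at the unique pointer; elsewhere put $w_3=0$. Every column meets \ins{start} or \ins{load} of its own level periodically, so its register is determined by rule~3. Then $w_5$ is determined by rule~4; in rows of $5$-level $0$ put $w_5=0$.

To check rule 5, suppose that a run of level $k$ succeeds at $p_1,p_2,p_3$. We claim that $T_k(p_2)$ is true. This is clear if $k$ is initial. Otherwise $e(p_2s_k)=1$, so the row of $p_2s_k$ has stop digit $4$. By~\eqref{commute}, the cell $p_1s_k$ lies $d_k$ rows below $p_2s_k$, and it shows stop digit $2$. By lemma~\ref{signature}, the row of $p_2s_k$ has $5$-level $k-1$. So $e(p_2s_k)=1$ means that $T_{k-1}(p_2s_k)$ is true, and the claim follows.

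By~\eqref{goal}, $k$ is not final. Also $T_k(p_3)$ is true, and the row of $p_3$ has $5$-level $k$ and stop digit $4$. Hence $e(p_3)=1$, and rule 5 holds.

\paragraph{Every forbidden walk is detected.}
Now suppose that all the rules hold, but $T_K(g_K)$ is true for some final level $K$ and some cell $g_K$. Let $k_0$ be the initial level of this walk. Put $g_{k-1}=g_ks_k$ for $k_0<k\le K$, so that $y(g_k)=a_k$ for $k_0\le k\le K$.

Let $(\xi_k,\theta_k)$ be the phases of the plane with origin $g_k$; some of these planes may overlap, which does not matter. Only the residue of $\theta_k$ modulo $Mq_k$ will be used, so we may treat $\theta_k$ as an integer. Put $j_k=\xi_k\bmod2^k$.

We look for heights $\tau_{k_0},\ldots,\tau_{K+1}$ such that, for $k_0\le k\le K$, the rows $\tau_k$ and $\tau_{k+1}$ of the plane of $g_k$ are the second and third rows of a run of level $k$ with address $j_k$. First we ask that
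\begin{itemize}
\item $\theta_k+\tau_k$ have $3$-level $k$ and address $j_k$;
\item $\theta_k+\tau_{k+1}$ have $5$-level $k$, stop digit $4$ and address $j_k$.
\end{itemize}
Each height is subject to at most one congruence modulo a power of $3$ and at most one modulo a power of $5$. So these conditions can be met, and they survive if any height is changed by a multiple of $M$.

Let $u_k,u'_k\in[0,M)$ be the residues of $\theta_k+\tau_k$ and $\theta_k+\tau_{k+1}$ modulo $M$. They form a job of level $k$; let $m_k$ be its number. Changing $\tau_{k_0+1},\tau_{k_0+2},\ldots$ in turn by multiples of $M$, we achieve $\tau_{k+1}-\tau_k=M+u'_k-u_k$ for all $k$. Then there are integers $n_k$ with
\[
\theta_k+\tau_k=Mn_k+u_k,\qquad \theta_k+\tau_{k+1}=Mn_k+M+u'_k .
\]
Adding $Mn$ to all the heights adds $n$ to all the $n_k$. The primes $q_k$ are distinct, so by the Chinese remainder theorem we can make $n_k\equiv3m_k\pmod{q_k}$ for all $k$ at once. By~\eqref{rows}, we have found the required runs. The run of level $k$ has its pointers in the column of $g_k$.

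We show by induction that each run succeeds in that column. For $k=k_0$ this just says that $y(g_k)=a_k$. Suppose that the run of level $k-1$ succeeds. By rule 5 there is a signal at
\[
v^{\tau_k}(g_{k-1})=v^{\tau_k}(g_k)s_k .
\]
The row of this cell has $5$-level $k-1$ and stop digit $4$. By lemma~\ref{signature}, the cell $v^{\tau_k-d_k}(g_k)s_k$ shows stop digit $2$. Since $y(g_k)=a_k$, the run of level $k$ succeeds.

For $k=K$ this contradicts rule 5. Hence $x\in X$ by~\eqref{goal}. Case (a) of theorem~\ref{main} is proved, and with it theorem~\ref{product}.

\section{Dealing with twisted kernels}
\label{sec:linked}

In case (b) a move may change the direction of a column. On the other hand, we now have planes that lie inside the cosets of $N$. All columns of such a plane see the same letter, so pointers are not needed. Each plane will listen along its columns and answer along its rows.

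For each $s\in S$ fix a chain $szs^{-1}=z_0,z_1,\ldots,z_m=z$ as in the definition of linked elements. The pairs $(z_{l-1},z_l)$ from these finitely many chains are called \emph{types}. We use one layer for each type $(z',z'')$. Its planes are the cosets $p\langle z',z''\rangle$, where multiplication by $z'$ moves one step up and multiplication by $z''$ moves one step to the right.

Give each initial level a type whose second element is $z$. Replace each non-initial level, with move $s$, by $m$ consecutive levels with the same letter and with the types $(z_0,z_1),\ldots,(z_{m-1},z_m)$ from the chain for $s$. The first of them has move $s$ and the others have move $1$. After renumbering, \eqref{goal} still holds, and the types $(v_k,h_k)$ of the levels satisfy
\begin{equation}\label{turn}
pv_k^{\,t}s_k=ps_kh_{k-1}^{\,t}\qquad(t\in\Z)
\end{equation}
for every non-initial $k$. So $s_k$ takes a column in the layer of level $k$ to a row in the layer of level $k-1$.

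The boards are built as before, with lemma~\ref{automaton} applied to the bases $(5,3)$. Columns are now scanned in base $5$ and show their stop digits, and rows are scanned in base $3$. A column of level $k\ge1$ with stop digit $4$ is called a \emph{$k$-column}. It has register marks exactly in the rows of $3$-level $k$, and other columns of finite level have none.

In the layer of type $(v_k,h_k)$, level $k$ has its runs in the rows congruent to
\[
2\cdot3^k-d_k,\qquad 2\cdot3^k,\qquad 2\cdot3^k+3^{k+1}\pmod{3^{3k+2}} .
\]
All these rows have $3$-level $k$, and the runs do not overlap since $d_k+3^{k+1}<3^{3k+2}$. The three instructions of a run are those of section~\ref{sec:program}, except that \ins{load} and \ins{read} also name the layer to be consulted, that of level $k-1$. Other rows are empty. Lemmas~\ref{clock} and~\ref{sync} enforce this schedule.

Each layer has its own signals and registers, and no wires. A cell with a register mark plays the role of both pointers. It updates the register as in rules 2 and 3. If its register is $1$, its instruction is not \ins{fail}, and under \ins{send} its signal is $1$. Registers are otherwise copied upward. We add one rule: signals are constant along columns.

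Let $x\in X$. Draw boards with finite levels, and put the signal $1$ exactly on those $k$-columns where $T_k$ is true. Registers are then determined in the columns that meet a nonempty instruction at a register mark; set the others to $0$. Suppose that the register of a $k$-column is $1$ in the third row of a run. Then the letter there is $a_k$. If $k$ is not initial, then by~\eqref{turn} the two consulted cells lie in one row, $d_k$ apart. The left one shows stop digit $2$ and the right one has a signal. By lemma~\ref{signature} the latter lies in a $(k-1)$-column, so $T_{k-1}$ is true there. In either case $T_k$ is true in our column. So $k$ is not final and the signal is $1$, as the rules require.

Conversely, suppose that the rules hold. We prove the following by induction on $k$: if $T_k(p)$ is true and $p$ lies in a $k$-column of the layer of level $k$, then $k$ is not final and this column has the signal $1$. For initial $k$, the instruction \ins{start} sets the register to $1$, and the third row of the run gives the claim.

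For other $k$, choose $t$ so that $pv_k^{\,t}$ lies in a \ins{read} row of level $k$, and $ps_kh_{k-1}^{\,t}$ lies in a $(k-1)$-column of the layer of level $k-1$. These are congruences modulo $3^{3k+2}$ and $5^k$, so such a $t$ exists. Since $h_{k-1}\in N$, the statement $T_{k-1}$ is true in that $(k-1)$-column, and by induction the column has the signal $1$. By lemma~\ref{signature}, the cell $ps_kh_{k-1}^{\,t-d_k}$ shows stop digit $2$. So by~\eqref{turn} our register is $1$ after \ins{load} and \ins{read}, and the claim follows.

Every row meets a $k$-column, and $T_k$ is constant along rows. Hence $T_k$ is false everywhere for every final $k$, and $x\in X$. Theorem~\ref{main} is proved.

\section{Final adjustments}
\label{sec:adjust}

It remains to derive the two corollaries.

\paragraph{Proof of corollary~\ref{kernels}.}
Let $C$ be the centralizer of $N$. The kernel of the map $\Gamma\to\mathrm{Out}(N)$ is $NC$. If this map has finite image, then (a) holds with $H=N$.

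Now let $N$ have a torsion-free solvable subgroup of finite index. As $N$ is finitely generated, we can choose such a subgroup $N_0$ to be characteristic in $N$, and hence normal in $\Gamma$. Let $L$ be maximal among the abelian subgroups of $N_0$ that are normal in $\Gamma$. It is nontrivial, because the last nontrivial term of the derived series of $N_0$ is such a subgroup. If $L$ has rank at least $2$, then any two nontrivial elements of $L$ are linked through a third one, and (b) holds with $C=\Gamma$.

So let $L\subset\mathbb{Q}$, and let $L'$ be the centralizer of $L$ in $N_0$. If $L'\ne L$, choose a nontrivial abelian subgroup $B/L$ of $L'/L$ that is normal in $\Gamma/L$. By maximality, $B$ is not abelian, so $[f,f']\ne1$ for some $f,f'\in B$. This commutator lies in $L$, which is central in $B$. Therefore $[f^n,f']=[f,f']^n\ne1$ for $n\ne0$, and $f$ has infinite order modulo $L$. So $f$ generates a copy of $\Z^2$ with each nontrivial element of $L$, and (b) holds again.

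Finally, let $L'=L$. Conjugation on $L$ gives a homomorphism $\chi\colon\Gamma\to\mathbb{Q}^*$ with $N_0\cap\ker\chi=L$. If $\chi(N_0)\subset\{\pm1\}$, then $L$ has finite index in $N_0$ and so is infinite cyclic. Its centralizer has index at most $2$ in $\Gamma$, and (a) holds.

Otherwise, take $f\in N_0$ with $\lambda=\chi(f)\ne\pm1$. Since $\mathbb{Q}^*$ is abelian, all conjugates of $f$ in $\Gamma$ lie in $Lf$. The orbits of $L$, acting on $Lf$ by conjugation, correspond to the elements of $L/(1-\lambda)L$. This group is finite: if $m$ is the numerator of $1-\lambda$, it is a quotient of $L/mL$, which is locally cyclic and has finite exponent. So if $C$ is the centralizer of $f$, then $LC$ has finite index in $\Gamma$, and (a) holds with $H=\langle f\rangle$.\qed

\paragraph{Proof of corollary~\ref{aperiodic}.}
Aubrun, Barbieri and Thomass\'e~\cite{abt} proved that every finitely generated group with decidable word problem has a strongly aperiodic effectively closed subshift. In an SFT that projects onto the pullback of such a subshift, all stabilizers lie in the kernel. For (i), apply theorem~\ref{product} to both projections and superimpose the two SFTs.

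For (ii), corollary~\ref{kernels} gives a nonempty SFT whose stabilizers lie in $N\cong\Z^d$. We superimpose a nonempty SFT in which no nontrivial element of $N$ fixes a configuration. If $d\ge2$, put a strongly aperiodic $\Z^d$-SFT on each coset of $N$. (One exists for $d=2$ by~\cite{berger}; for larger $d$, superimpose its pullbacks along the coordinate projections.)

If $N=\langle z\rangle$, let $H=N$ and let $C$ be the centralizer of $z$. The proof of lemma~\ref{planes} allows $U=\{z\}$. Draw a strongly aperiodic $\Z^2$-SFT on the planes. The plane with origin $1$ lies in $C$, so the shift by $z^n$ moves it vertically by $n$ rows, and cannot fix a configuration unless $n=0$.\qed

\section{Final remarks}
\label{sec:remarks}

The finite alphabet is essential: by Jeandel's observation reported in~\cite{drs}, theorem~\ref{product} fails for a Cantor alphabet already when $G=H=\Z$. For non-amenable $G$ the situation is better. Every effectively closed action of such a group on a closed subset of the Cantor space is a factor of an effectively closed subshift~\cite[Theorem~4.6]{selfsim}. So, under the assumptions of theorem~\ref{main}, its pullback is a factor of an SFT.

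The kernel has to be infinite in general, since there are effectively closed subshifts on $\Z$ that are not sofic. Is every infinite finitely generated kernel enough? We have shown this for all direct products and for the kernels of corollary~\ref{kernels}, but we can neither prove nor refute the general statement. Our construction needs Euclidean planes whose columns lie in the cosets of $N$. A natural case to try next is a hyperbolic group $F_n\rtimes\Z$ projected onto $\Z$, where neither (a) nor (b) holds.

\end{document}
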